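\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\nc}{\newcommand}
\nc{\BA}{{\mathbb A}}\nc{\BC}{{\mathbb C}}\nc{\BG}{{\mathbb G}}
\nc{\BP}{{\mathbb P}}\nc{\BQ}{{\mathbb Q}}\nc{\BZ}{{\mathbb Z}}
\nc{\CB}{{\mathcal B}}\nc{\CF}{{\mathcal F}}\nc{\CG}{{\mathcal G}}
\nc{\CK}{{\mathcal K}}\nc{\CL}{{\mathcal L}}\nc{\CM}{{\mathcal M}}
\nc{\CO}{{\mathcal O}}\nc{\CP}{{\mathcal P}}\nc{\CR}{{\mathcal R}}
\nc{\CV}{{\mathcal V}}\nc{\CW}{{\mathcal W}}\nc{\CX}{{\mathcal X}}
\nc{\fg}{{\mathfrak g}}\nc{\fj}{{\mathfrak j}}\nc{\ft}{{\mathfrak t}}
\nc{\tC}{{\widetilde C}}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}\DeclareMathOperator{\Hom}{Hom}
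\DeclareMathOperator{\Ext}{Ext}

\title[Uhlenbeck spaces for K3 surfaces]{Uhlenbeck spaces for K3 surfaces and affine Lie algebras: the Donaldson and Verlinde formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simple simply connected group of rank at least two. We study the Uhlenbeck space of $G$-bundles with large second Chern class on a polarized K3 surface. We compute its degree, that is, the algebro-geometric Donaldson invariant of K3 with gauge group $G$. For $G$ of type $D$ or $E$ and a primitive polarization we prove a Verlinde formula. The number of sections of the determinant line bundle is the Hilbert function of a weighted projective space, whose weights are the dual Kac labels of the affine Lie algebra of $G$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Finkelberg, Gaitsgory and Kuznetsov \cite{fgk} built the Uhlenbeck space for $\BA^2$ out of quasimaps into the Kashiwara flag scheme. Their construction makes sense for every simple group $G$, and it was developed in that generality in \cite{bfg}. Their aim was to understand Uhlenbeck compactifications as algebraic varieties, and they pointed out that the method is confined to the affine plane.

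For a projective surface and arbitrary $G$ an algebraic Uhlenbeck space was constructed by Balaji \cite{ba}, following Li \cite{li}. It has an ample determinant line bundle, and hence two basic invariants. The degree of this bundle is the algebro-geometric Donaldson invariant. The dimension of its space of sections is the $K$-theoretic Donaldson invariant, which is the analogue for surfaces of the Verlinde number. For $SL_N$ both are computed on moduli spaces of torsion free sheaves, and these have no smooth counterpart for other groups. As far as we know, neither invariant has been computed outside type $A$ on any surface with $p_g>0$. We compute them for K3 surfaces.

\subsection{}\label{table}
Let $G$ be simple and simply connected, of rank $r\ge2$. Let $m_0=1,m_1,\dots,m_r$ be the dual Kac labels of its affine Lie algebra, so that $h=\sum m_i$ is the dual Coxeter number. We attach an integer $d_i$ to each $m_i$ by the following table.
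$$
\begin{array}{c|llllll}
 & m_i=1 & m_i=2 & m_i=3 & m_i=4 & m_i=5 & m_i=6\\ \hline
A_r & 0,2,3,\dots,r+1\\
B_r & 0,2,4 & 6,8,\dots,2r\\
C_r & 0,2,4,\dots,2r\\
D_r & 0,2,4,r & 6,8,\dots,2r-2\\
G_2 & 0,2 & 6\\
F_4 & 0,2 & 6,8 & 12\\
E_6 & 0,2,5 & 6,8,9 & 12\\
E_7 & 0,2 & 6,8,10 & 12,14 & 18\\
E_8 & -4 & 6,8 & 12,14 & 18,20 & 24 & 30
\end{array}
$$
Let $R_s$ be the set of short roots, $r_s$ the number of short simple roots, and $\ell$ the ratio of the squared root lengths. In the simply laced case $R_s=\emptyset$, $r_s=0$ and $\ell=1$. For an integer $k$ put
\begin{equation}\label{constants}
\begin{gathered}
n=hk-\dim G,\qquad \nu_i=m_ik-2d_i+1,\\
e=|R_s|\Big(\frac k{\ell r}-1\Big)-r_s,\qquad c_{G,k}=\ell^{\,e}\prod_{i=0}^r m_i^{-\nu_i}.
\end{gathered}
\end{equation}

Let $S$ be a K3 surface with an ample class $H$. Let $X$ be the normalized Uhlenbeck space of $G$-bundles on $S$ with $c_2=k$, and $\mu(H)$ its determinant line bundle. The dimension of $X$ is $2n$. The bundle $\mu(H)$ is only $\BQ$-Cartier on $X$, so its degree is a rational number. We prove (Theorem \ref{donaldson}) that if $k$ exceeds a bound depending only on $G$, then
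$$\mu(H)^{2n}=c_{G,k}\,\frac{(2n)!}{n!}\Big(\frac{H^2}2\Big)^n .$$
For example, $c_{E_8,k}=2^{233-26k}\,3^{109-12k}\,5^{47-5k}$.

\subsection{}
Now let $G$ be of type $D$ or $E$, and let $H$ be primitive with $H^2=2g-2$. For the same $k$ we prove (Theorem \ref{verlinde}) the Verlinde formula
$$\dim H^0(X,\mu(H))=\text{the coefficient of $t^g$ in }\prod_{i=0}^r(1-t^{m_i})^{-\nu_i}.$$
We have not seen this formula before, even as a conjecture.

\subsection{}
In type $A$ we have $c_{G,k}=1$. The degree formula is then due to Friedman--Morgan \cite{fm0} and O'Grady \cite{og} for $SL_2$. Kronheimer \cite{kr} obtained its analogue for bundles of coprime rank and degree. The Verlinde numbers of K3 surfaces in type $A$ are binomial coefficients; see \cite{gny,go}.

Witten's argument \cite{wit} (see also \cite{mm}) predicts that the Donaldson series of K3 is a sum of Gaussians, with exponents proportional to the gluino condensate of the $N=1$ gauge theory. Davies, Hollowood and Khoze \cite{dhk} calculated this condensate for all $G$ by physical methods. In every type, the $h$-th power of the value in their Table 1 equals our ratio $c_{G,k+1}/c_{G,k}$.

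Several ideas below are borrowed. The fibration of the moduli space on an elliptic surface over a weighted projective space is due to Friedman, Morgan and Witten \cite{fmw}. We describe its fibers as Donagi and Gaitsgory do \cite{dg}. The estimate for the boundary adapts Donaldson's counting argument \cite{do}. The use of deformations of K3 surfaces follows O'Grady \cite{og}, and Lemma \ref{equidim} is Matsushita's argument \cite{ma}.

\subsection{}
The paper is organized as follows. In \S2 we construct $X$ in families of K3 surfaces and show that both invariants depend only on $H^2$. In \S3 we study the theta functions of the affine Lie algebra on the fibers of an elliptic K3 surface. In \S4 we use them to map $X$ to a weighted projective space, and we find the polarization of the general fiber. This map plays the role of the map in \cite{fgk} that sends a bundle to its divisor of jumping lines. The two formulas are proved in \S5 and \S6.

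\subsection{}
Let us say what is not done here. We do not make the bound on $k$ explicit. We do not compare the degree with an invariant defined by differential topology. We have no Verlinde formula for groups that are not simply laced, or for polarizations that are not primitive.

\section{Uhlenbeck spaces in families}

\subsection{Notation}
We work over $\BC$. Let $T\subset G$ be a maximal torus, $W$ the Weyl group and $Z$ the center of $G$. Let $\Lambda\subset\Lambda'$ be the coroot and coweight lattices, and $Q$ the root lattice. We identify $\ft$ with $\ft^*$ by the invariant form for which long roots have square $2$. Then $\alpha^\vee=\alpha$ for a long root, and $\alpha^\vee=\ell\alpha$ for a short one. Note that $h\ge3$.

\subsection{Instantons}
Fix a K\"ahler metric on $S$ in the class $H$. For a $G$-bundle $E$ the number $c_2(E)=c_2(\ad E)/2h$ is an integer. By \cite{rs}, $\ad E$ is slope polystable if and only if $E$ comes from an anti-self-dual connection for the compact form of $G$. In that case we call $E$ an {\em instanton}, and write $G'$ for the Zariski closure of its holonomy group. This group is reductive, and it is connected because $S$ is simply connected. Since $\fg'\subset\fg$ is invariant under holonomy, $\ad E$ is stable if and only if $G'=G$.

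Let $M=M(S,H)$ be the moduli space of $G$-bundles with $c_2=k$ and $\ad E$ slope stable. Their automorphism group is $Z$, and $H^0(\ad E)=H^2(\ad E)=0$. So $M$ is smooth of dimension $2n$, and Serre duality gives Mukai's symplectic form $\omega$ on it.

Let $\CG$ be the Gieseker moduli space of sheaves of rank $\dim G$ with trivial determinant and $c_2=2hk$. A point of $M$ over $V\in\CG$ is determined by a Lie bracket of type $\fg$ on $V$, up to a scalar, and a trivialization of the associated $\operatorname{Out}(G)$-torsor. Hence $M$ is quasiprojective. The map $M\to\CG$ is unramified, since $\fg$ is a direct summand of $\operatorname{End}\fg$.

\begin{lemma}\label{small}
There is a constant $\frac12\le\kappa<1$, depending only on $G$, such that the instantons with $c_2=k'$ and $G'\ne G$ are parametrized by countably many varieties of dimension at most $2\kappa hk'$.
\end{lemma}

{\sl Proof:} There are countably many $G'$ up to conjugacy, so it suffices to bound $h^1(\fg'_E)$. The center of $\fg'$ contributes nothing, as $H^1(\CO_S)=0$. A simple factor $\fg'_j$ contributes $c_2(\fg'_{j,E})-2\dim\fg'_j$.

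The Killing form of $\fg'_j$ is $\kappa_j$ times the restriction of the Killing form of $\fg$. Here $\kappa_j<1$, because $\fg'_j$ acts nontrivially on $\fg/\fg'_j$. Only finitely many values $\kappa_j$ occur, and we take $\kappa$ to bound them all. Second Chern classes of instantons are squared $L^2$-norms of the curvature, so $\sum_jc_2(\fg'_{j,E})\le\kappa\,c_2(\ad E)=2\kappa hk'$. \qed

\medskip
From now on $k$ is so large that $2\kappa hk\le2n-4$. Further lower bounds on $k$, depending only on $G$, are imposed in \ref{sections} and in Lemma \ref{nonzero}.

\subsection{Determinant line bundles}\label{det}
For a family of connected nodal curves, the stack of $G$-bundles on the fibers carries a line bundle $\Theta$, trivialized along the trivial bundle \cite{fa2,bf}. Its $2h$-th power is the normalized inverse determinant of the cohomology of $\ad E$. On a smooth curve it is the ample generator of the Picard group. On a nodal curve it is the product of the generators pulled back from the components of the normalization. The center $Z$ acts trivially on it.

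Restriction to a nodal curve $C\subset S$ thus gives a line bundle $\mu(C)$ on $M$. As $C$ moves in a linear system we get a connected family of $2h$-th roots of one line bundle, so $\mu(C)$ does not change. It is also additive in $C$. We obtain a homomorphism $\mu:\Pic S\to\Pic M$. The bundle $\mu(L)^{2h}$ is the restriction of Le Potier's determinant bundle $\lambda(L)$ on the stack of sheaves, and $\lambda(H)$ descends to $\CG$ \cite[\S8.1]{hl}.

Consider pairs $(C,\CW)$, where $C\in|aH|$ is smooth and $\CW$ is a vector bundle on $C$ of rank $b$ with $\chi(\CW)=0$. They form an irreducible stack. Each pair defines a section $\theta_{C,\CW}$ of $\lambda(H)^{ab}$, which is nonzero at $\CF$ exactly when $R\Gamma(\CF\otimes^L\CW)=0$. By boundedness, the restriction theorems \cite[Ch.~7]{hl} and Faltings' criterion for semistability \cite{fa1}, we can fix $a,b$ with the following property. For each slope semistable $\CF$ of rank $\dim G$ with trivial determinant and $c_2\le2hk$, a general pair has $\theta_{C,\CW}(\CF)\ne0$.

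In particular $\lambda(H)$ is semiample on $\CG$. By Li's theorem \cite[Theorem 8.2.11]{hl}, no curve of $\lambda(H)$-degree zero passes through a slope stable vector bundle.

\subsection{Uhlenbeck space}
Let $\overline M$ be the normalization of $\CG$ in $M$. We define
$$X=X(S,H)=\Proj\bigoplus_{j\ge0}H^0(\overline M,\lambda(H)^j).$$
This is the normalization in $M$ of Li's Uhlenbeck space; compare \cite{ba}. By Zariski's main theorem, $M$ is a dense open subset of $X$. We write $\mu(L)$ also for the reflexive extension of $\mu(L)$ to $X$.

Consider a family $(S_u,H_u)$ over a smooth connected curve $U$. The spaces $M_u$ form a smooth family $\CM\to U$. Pairs $(C,\CW)$ extend to nearby fibers, so $\lambda(H)$ is relatively semiample. The same construction therefore gives a normal scheme $\CX\supset\CM$, flat and projective over $U$. We also allow $U$ to be a point.

\begin{proposition}\label{boundary}
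For every $u\in U$ we have $\dim(\CX_u-M_u)\le2n-4$.
\end{proposition}

{\sl Proof:} Choose $2n-3$ very general pairs $(C_j,\CW_j)$ on $S_u$. They give sections $\theta_j$ of an ample line bundle on $\CX_u$. It suffices to show that these have no common zero on the projective variety $\CX_u-M_u$.

A point $x$ of this variety is the center of a disc whose other points lie in $\CM$. After a ramified base change, the disc comes from a flat family of semistable sheaves $\CF_w$ with $\CF_w=\ad E_w$ for $w\ne0$. Choose K\"ahler metrics depending smoothly on $w$. By Uhlenbeck's theorem \cite[\S4.4]{dk}, along some sequence $w_i\to0$ the connections converge to an ideal instanton $(E',\zeta)$. Here $E'$ is an instanton on $S_u$ with $c_2=k'$, and $\zeta$ is an effective zero-cycle of degree $k-k'$. The convergence is smooth away from $\zeta$. If $\zeta=0$ and $E'$ has holonomy $G$, then $x=E'\in M_u$, which is excluded.

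So $E'$ belongs to one of countably many families of some dimension $d$ with
$$d+2\deg\zeta\le2n-4.$$
Indeed, if $G'=G$ the left side is $2n-2(h-1)(k-k')$ with $k'<k$. If $G'\ne G$ it is at most $2\kappa hk$ by Lemma \ref{small}. No three of the curves $C_j$ have a common point, so at most $2\deg\zeta$ of them meet $\zeta$. Since the pairs are very general, at most $d$ of the $\theta_j$ vanish at $\ad E'$. Hence there is an index $j$ with $C_j\cap\zeta=\emptyset$ and $\theta_j(\ad E')\ne0$.

We claim that $\theta_j(\CF_0)\ne0$. Put $(C_j,\CW_j)$ into a versal family of pairs $(C_s,\CW_s)$ at $s=0$, and extend this family over the disc. The function $\theta(s,w)=\theta_{C_s,\CW_s}(\CF_w)$ is holomorphic, and $\theta(s,0)$ is not identically zero by \ref{det}. Suppose that $\theta(0,0)=0$. By Hurwitz's theorem there are $s_i\to0$ with $\theta(s_i,w_i)=0$ for large $i$. But the $\bar\partial$-operators of $\ad E_{w_i}\otimes\CW_{s_i}$ converge smoothly to that of $\ad E'\otimes\CW_j$, which is invertible. This contradiction proves that $\theta_j(x)\ne0$. \qed

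\subsection{Deformation invariance}

\begin{proposition}\label{invariance}
{\rm(a)} $X$ has terminal singularities and trivial canonical bundle, and $\omega$ extends to a resolution of $X$. Moreover, $H^i(X,\mu(H))=0$ for $i>0$.

{\rm(b)} For primitive $H$, the following depend only on $H^2$: the number of components of $X$, the collection of their degrees with respect to $\mu(H)$, and $\dim H^0(X,\mu(H))$.
\end{proposition}

{\sl Proof:} (a) By Proposition \ref{boundary}, $X-M$ has codimension at least $4$. By Flenner's theorem \cite{fl}, a $2$-form on the smooth locus then extends to a resolution. So $X$ has symplectic singularities. These are terminal when the singular locus has codimension at least $4$ \cite{na}. The last statement is Kawamata--Viehweg vanishing \cite[Theorem 2.70]{km}.

(b) The moduli space of primitively polarized K3 surfaces of given degree is irreducible, so it suffices to treat a family over a curve $U$. The fiber $\CX_u$ is a Cartier divisor in a normal variety, and the smooth variety $M_u$ is dense in it. Hence it is reduced, and its normalization is $X(S_u,H_u)$.

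Locally over $U$ the form $\omega^n$ trivializes $K_\CX$, and the different on the normalization of $\CX_u$ is zero. By (a) and inversion of adjunction \cite[Theorems 4.9, 4.16]{ko2}, the pair $(\CX,\CX_u)$ is purely log terminal and $\CX_u$ is normal. Thus $\CX_u=X(S_u,H_u)$, and the claims about components and degrees follow.

The sheaf $\mu(H)$ on $\CX$ is that of a $\BQ$-Cartier Weil divisor on a klt variety, so it is Cohen--Macaulay \cite[Corollary 5.25]{km}. It is therefore flat over $U$, with reflexive restrictions to the fibers. So $\chi(X,\mu(H))$ is constant, and it equals $h^0$ by (a). \qed

\subsection{Chambers}\label{chambers}
The {\em walls} in the ample cone of $S$ are the hyperplanes $\xi^\perp$ with $\xi\in\Pic S$ and $-N_0\le\xi^2<0$, where $N_0$ depends only on $G$ and $k$; see \cite[\S4.C]{hl}. They are locally finite. Inside a chamber, $M$, $\CG$ and $\overline M$ do not depend on $H$, and all the $\lambda(L)$ descend to $\CG$. If an ample class $H_0$ lies in the closure of the chamber of $H$, then $M(S,H_0)$ is open in $M(S,H)$.

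For $L$ in the chamber the bundles $\lambda(L)$ are semiample on $\overline M$. They contract the same curves, because the chamber is open. So $X$ depends only on the chamber, and $\mu(L)$ is $\BQ$-Cartier on $X$ for every $L\in\Pic S$.

\section{Theta functions on an elliptic K3 surface}

\subsection{The algebra of theta functions}
Fix an elliptic K3 surface $\pi:S\to\BP^1$ with $24$ nodal fibers, a section $\sigma$, and $\Pic S=\BZ\sigma\oplus\BZ F$, where $F$ is the class of the fibers $F_b$. The class $\sigma+jF$ has square $2j-2$, and it is ample for $j>2$.

Let $\CB\to\BP^1$ be the stack of $G$-bundles on the fibers. It is smooth with irreducible fibers. Let $Y=\Lambda\otimes\Pic^0_{S/\BP^1}$ be the scheme of $T$-bundles of degree zero on the fibers. Let $\CR_p$ be the sheaf on $\BP^1$ of $W$-invariant sections of $\Theta^p$ on $Y$, and put $\CR=\bigoplus_{p\ge0}\CR_p$.

Over the smooth fibers we use the following results \cite{lo,bs,la,fm}. The algebra $\CR$ is locally a polynomial algebra on generators of degrees $m_0,\dots,m_r$. It coincides with the algebra of sections of the powers of $\Theta$ on $\CB$. The common zeros of its sections of positive degree are the unstable bundles. The semistable bundles map to $\Proj\CR=Y/W$, and the fibers of this map are the S-equivalence classes.

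Let $P_p$ be the set of dominant weights of level at most $p$. Near a nodal fiber, with Tate parameter $q$, we have $Y=(T\times\text{disc})/q^\Lambda$. For $q\ne0$ a basis of $\CR_p$ is formed by the orbit sums of the affine Weyl group:
$$\vartheta_\gamma=\sum_{\gamma'\in W\gamma+p\Lambda}q^{(|\gamma'|^2-|\gamma|^2)/2p}z^{\gamma'},\qquad \gamma\in P_p,\ z\in T.$$
We write $\vartheta_0$ for the one with $p=1$ and $\gamma=0$.

\begin{lemma}\label{nodal}
Over all of $\BP^1$, the algebra $\CR$ is locally polynomial on generators of degrees $m_i$, and its sections extend to $\CB$. The scheme $Y/W$ is obtained from $\Proj\CR$ by removing the divisor $\vartheta_0=0$ from each nodal fiber. A bundle on a nodal fiber with $\vartheta_0\ne0$ is trivial on the normalization. It is thus a conjugacy class in $G$, and its image in $T/W$ is that of its semisimple part.
\end{lemma}

{\sl Proof:} At $q=0$ the series $\vartheta_\gamma$ becomes $\sum_{\gamma'\in W\gamma}z^{\gamma'}$. These sums are linearly independent, so the $\vartheta_\gamma$ form a basis of $\CR_p$ at $q=0$ too. The fiber of $\CR$ there is the Rees algebra of $\BC[T]^W$ for the filtration by level. It is freely generated by $\vartheta_0$ and the orbit sums of the fundamental weights. This gives the statements about $\CR$ and $Y/W$.

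The $T$-bundles are dense in the irreducible divisor $\CB_b\subset\CB$. So a section that is regular on $Y$ has no pole along $\CB_b$. On the open part $[G/G]\subset\CB_b$ of bundles trivial on the normalization, our sections are class functions, and $\vartheta_0=1$. The complement of $[G/G]$ is an irreducible divisor. Since $\Theta$ is nontrivial on $\CB_b$, the section $\vartheta_0$ vanishes on this divisor. \qed

\subsection{Degrees of the generators}
Let $\CV_p=\CR_p/\sum_{0<j<p}\CR_j\CR_{p-j}$. This is a vector bundle on $\BP^1$ of rank $\#\{i:m_i=p\}$.

\begin{lemma}\label{degrees}
$\deg\CV_p=2\sum_{m_i=p}d_i$.
\end{lemma}

{\sl Proof:} The Hodge bundle of $\pi$ is $\CO(2)$. For $G\ne E_8$, Wirthm\"uller's theorem \cite{wir} says that the $W$-invariant weak Jacobi forms are freely generated over the modular forms by forms of weight $-d_i$ and index $m_i$; see also \cite[Part III]{fm}. Thus $\CV_p=\bigoplus_{m_i=p}\CO(2d_i)$.

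For $E_8$ this theorem fails, and we compute directly. The series $q^{|\gamma|^2/2p}\vartheta_\gamma$, $\gamma\in P_p$, transform with weight $r/2=4$ through a finite representation of the modular group. So a power of their wedge product is a section of the same power of $\det\CR_p\otimes\CO(8|P_p|)$. It vanishes only at the $24$ nodal fibers, and
$$\deg\CR_p=\frac{12}p\sum_{\gamma\in P_p}|\gamma|^2-8|P_p|.$$
The bundle $\CR_p$ is filtered by the products of symmetric powers of the $\CV_j$ of total degree $p$. This determines $\deg\CV_p$ by induction:
$$
\begin{array}{c|rrrrrr}
p&1&2&3&4&5&6\\ \hline
|P_p|&1&3&5&10&15&27\\
\sum|\gamma|^2&0&6&20&80&170&488\\
\deg\CR_p&-8&12&40&160&288&760\\
\deg\CV_p&-8&28&52&76&48&60
\end{array}
$$
The last row agrees with the table in \ref{table}. \qed

\subsection{The space of sections}\label{sections}
Let $A$ be the variety of homomorphisms of graded algebras $\CR\to\bigoplus_p\CO(pk)$. Suppose a homomorphism is given on the subalgebra generated in degrees less than $p$. The obstruction to extending it to degree $p$ lies in $\Ext^1(\CV_p,\CO(pk))$, and the extensions form a torsor under $\Hom(\CV_p,\CO(pk))$.

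We take $k$ so large that all the bundles $\CV_p^*(pk-4)$ have no $H^1$. Then $A$ is an affine space. Evaluation of $1$-jets at two distinct points of $\BP^1$ is smooth and surjective on $A$, with affine spaces as fibers. By Lemma \ref{degrees}, the natural action of $\BG_m$ on $A$ has $\sum_{m_i=p}\nu_i$ coordinates of weight $p$. Thus
\begin{equation}\label{hilbert}
\sum_j\dim\BC[A]_j\,t^j=\prod_{i=0}^r(1-t^{m_i})^{-\nu_i}.
\end{equation}
Since $2\sum d_i=\dim G+r$, the weighted projective space $\BP(A)$ has dimension $n$. Its degree is $\CO(1)^n=\prod m_i^{-\nu_i}$.

A $G$-bundle $E$ on $S$ is a section of $\CB\to\BP^1$. By Riemann--Roch, $\Theta$ has degree $c_2(E)$ along this section. So if $c_2(E)=k$, evaluation of the theta functions gives a point $a(E)\in A$, defined up to $\BG_m$. It is nonzero when $E$ is semistable on a general fiber.

\subsection{Cameral curves}\label{cameral}
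Let $Y^1\subset Y$ consist of the points with trivial stabilizer in $W$, and the points of smooth fibers whose stabilizer is generated by one reflection. The complement of $Y^1/W$ in $\Proj\CR$ has codimension at least $2$. So does the locus over which $\BG_m$ has nontrivial stabilizers. A general $a\in A$ therefore defines a section $\bar a:\BP^1\to Y^1/W$ that avoids this locus and is transverse to the branch divisor. Its preimage $\tC\subset Y$ is a smooth curve, and $\varpi:\tC\to\BP^1$ is a $W$-cover whose local monodromies are reflections.

\begin{lemma}\label{curve}
For general $a$ the curve $\tC$ is connected. The number $N_s$ of branch points whose monodromy is the reflection in a short root satisfies $N_s/2-r_s=e$.
\end{lemma}

{\sl Proof:} Fix $b_0\in\BP^1$ and a general value $a(b_0)$. The sections with this value form an affine space $A'$. The evaluation map from $A'\times(\BP^1-b_0)$ to the cone over $\Proj\CR$ has irreducible fibers, and $Y$ is irreducible. So the total space of the curves $\tC$ over $A'$ is irreducible. It has a section over $A'$, given by a point over $b_0$, so its general fiber is connected.

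Each root is a homomorphism $\alpha:Y\to\Pic^0_{S/\BP^1}\subset S$, and the fixed locus of $s_\alpha$ is $\alpha^{-1}(\sigma)$. Taking traces gives $\sum_{\alpha\in R_s}\alpha(x)^2=h_s\,(x,x)$ with $h_s=2|R_s|/\ell r$. Therefore $\bigotimes_{\alpha\in R_s}\alpha^*\CO(\sigma)$ and $\Theta^{h_s}$ differ, up to torsion, by a line bundle from the base. Restriction to the zero section shows that this line bundle is $\CO(-2|R_s|)$. Taking degrees on $\tC$, we get $N_s|W|=(h_sk-2|R_s|)\,|W|$. \qed

\section{The abelian fibration}

\subsection{Bundles with a given cameral curve}
Fix a general $a\in A$. We define analytic sheaves on $\BP^1$, and a complex torus, by
$$\fj=(\varpi_*\CO_\tC\otimes\ft)^W,\qquad \CK=(\varpi_*\Lambda')^W,\qquad P=H^1(\fj)/H^1(\CK).$$
The quotient $P$ is compact by Hodge theory on $\tC$.

\begin{proposition}\label{torsor}
The $G$-bundles $E$ on $S$ with $c_2=k$ and $a(E)=a$, up to scaling, form a torsor under $P$. For each of them $\pi_*\ad E=\fj$, and $h^0(F_b,\ad E)=r$ for all $b$.
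\end{proposition}

{\sl Proof:} By Lemma \ref{nodal}, these are the sections of $\CB$ that lift $\bar a$. Let $y\in\tC$ lie over $b$. Let $G_y$ be the subgroup $T$, or the Levi subgroup of semisimple rank one, whose Weyl group $W_y$ is the stabilizer of $y$. It is the automorphism group of the $G$-bundle $E_y$ induced from $y$, and $H^1(F_b,\ad E_y)=\fg_y$.

Extend $y$ to a $W_y$-fixed section of $Y$ over a small disc $\Delta\ni b$. Deforming $E_y$ by the elements of $\fg_y\otimes R^1\pi_*\CO_S$ identifies the map $\CB\to Y/W$, over a neighborhood of $\bar a(b)$, with
$$[\fg_y/G_y]\times\Delta\longrightarrow(\ft/W_y)\times\Delta$$
over a neighborhood of the origin. This is the slice given by the Jordan decomposition of semistable bundles; see \cite{fm,fgl}. At a nodal fiber $G_y=T$, and it is the usual slice to a regular semisimple conjugacy class.

So locally on $\BP^1$ a lift of $\bar a$ is a function $\phi:\Delta\to\fg_y$ with prescribed invariants, up to conjugation. Since $\bar a$ is transverse to the branch divisor, $\phi$ takes regular values. Hence all lifts are locally isomorphic, and $h^0(F_b,\ad E)=r$. Their automorphisms are the centralizers of $\phi$, which form a sheaf $J$ of commutative groups with Lie algebra $\fj$. Thus the lifts form a gerbe banded by $J$, as in \cite{dg}.

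The map $\exp:\fj\to J$ has constructible kernel, and its cokernel is supported at the branch points. So $H^2(\BP^1,J)=0$. Lifts therefore exist, and they form a torsor under $H^1(J)$. They are algebraic by GAGA.

The fibers of $J/Z$ are $T/Z$ or $(Z(G_y)/Z)\times\BG_a$, and these groups are connected. This gives an exact sequence $0\to\CK\to\fj\to J/Z\to0$. So $H^1(J/Z)$ is an extension of $H^2(\CK)$ by $P$. As $\tC$ is connected, $H^2(\CK)$ is the group of coinvariants $\Lambda'_W=\Lambda'/\Lambda$, of order $|Z|$. On the other hand, the exact sequence
$$0\to H^1(J)\to H^1(J/Z)\to H^2(\BP^1,Z)\to0$$
shows that $H^1(J)$ has index $|Z|$. Since $P$ is divisible, $H^1(J)=P$. \qed

\subsection{Stability}
The lattice $\Pic S$ has only finitely many vectors of each nonzero square, so there are finitely many walls. Until the end of this section, $H$ lies in the chamber that contains $\sigma+jF$ for all large $j$.

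\begin{lemma}\label{stable}
The bundles of Proposition \ref{torsor} belong to $M$.
\end{lemma}

{\sl Proof:} We must show that $\ad E$ is stable for $\sigma+jF$ with $j\gg0$. It is semistable on a general fiber, and the $(\sigma+3F)$-degrees of its subsheaves are bounded above. So we need only consider proper saturated subsheaves $V$ of fiber degree zero. Then $c_1(V)=-mF$, and we must show that $m>0$.

On the geometric generic fiber, $\ad E=(\ft\otimes\CO)\oplus\bigoplus_\alpha\CL_\alpha$ with distinct nontrivial line bundles $\CL_\alpha$. The Galois group acts through all of $W$. So $V$ is generically the sum of some of three pieces: the Cartan part, the long root spaces and the short root spaces. The Killing form is generically nondegenerate on $V$. Taking its determinant gives $m\ge0$, with equality only if $V$ is an orthogonal direct summand.

Suppose that it is one. Replacing $V$ by $V^\perp$ if necessary, we may assume that $V$ consists of root spaces. Take a branch point $b$ belonging to a root length that occurs in $V$. One exists because the local monodromies generate $W$. The semistable bundle $V|_{F_b}$ has $\CO$ as a Jordan--H\"older factor, so it has a section. By semicontinuity $V^\perp|_{F_b}$ has at least $r$ sections. This contradicts $h^0(F_b,\ad E)=r$. \qed

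\subsection{The morphism to $\BP(A)$}\label{morphism}
In our chamber every sheaf in $\CG$ is semistable on a general fiber. So $E\mapsto a(E)$ is a morphism $f:M\to\BP(A)$, and a polynomial of degree $j$ on $A$ gives a section of $\mu(jF)$.

The sections $\theta_{F_b,\CW}$ of $\lambda(F)$, with $F_b$ smooth and $\CW$ a line bundle of degree zero, have no common zero on $\CG$. On $M$ they are pulled back from $\CB_b$, so they are polynomials on $A$. As $X$ is normal and $\mu(F)$ is $\BQ$-Cartier, $f$ extends to a morphism
$$f:X\to\BP(A),\qquad f^*\CO(1)=\mu(F).$$
By Proposition \ref{torsor} and Lemma \ref{stable}, a general fiber meets $M$ in a torsor under $P$. This torsor is compact and dense in the fiber, so it is the whole fiber. In particular $X$ is nonempty and $\dim P=n$. The bundle $\mu(\sigma)$ is ample on this fiber, since $\mu(H)$ is ample and $\mu(F)$ is trivial there.

\subsection{Polarization of the fibers}

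\begin{proposition}\label{polarization}
On a general fiber of $f$ we have $\mu(\sigma)^n=n!\,\ell^{\,e}$.
\end{proposition}

{\sl Proof:} We first show that $c_1(\mu(\sigma))$, viewed as an alternating form on $H_1(P,\BQ)=H^1(\CK_\BQ)$, is up to sign the cup product defined by $(\ ,\ )$.

Fix a bundle $E$ in the fiber. Away from the ramification points, $\varpi^*(E|_\sigma)$ has a tautological reduction to $T$. It extends to a Borel reduction on $\tC$, which is preserved by $\varpi^*J$. Now twist $E$ by the universal $J$-torsor. This exists after an isogeny of $P$, which is harmless for rational classes. We get a family of Borel bundles on $\tC$. Their $T$-bundles differ from a fixed one by a $W$-equivariant $T$-bundle $\CP$ on $P\times\tC$.

The class $c_1(\CP)$ is $W$-invariant, and $\ft^W=0$. So its only K\"unneth component is the one in $H^1(P)\otimes H^1(\tC)\otimes\ft$, and this component is the inclusion $H^1(\CK_\BQ)\subset H^1(\tC,\BQ)\otimes\Lambda$. For a bundle induced from $T$ we have $c_2=-\frac12(c_1,c_1)$, and $c_1(\mu(\sigma))$ is the integral of $c_2$ along $\sigma$. Integrating along $\tC$ and dividing by $|W|$ proves the claim.

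It remains to show that the discriminant $\delta$ of the cup product on $H^1(\CK)$ is $\ell^{2e}$. Choose standard loops around the $N$ branch points. Their monodromies are reflections $s_i$ in roots $\beta_i$, with $s_1\cdots s_N=1$. The $s_i$ generate $W$, so the $\beta_i$ generate $Q$ and the $\beta_i^\vee$ generate $\Lambda$. The cohomology of $\CK$, and that of its Verdier dual, are computed by the complexes
$$\Lambda'\to\bigoplus_i\BZ\beta_i^\vee\to\Lambda',\qquad\qquad Q\to\bigoplus_i\BZ\beta_i\to Q.$$
In both, the maps are $x\mapsto((1-s_i)x)_i$ and $(x_i)\mapsto\sum s_1\cdots s_{i-1}x_i$. The two complexes coincide over $\BQ$, and this identification induces the cup product.

We compute their relative index in two ways. Since $[Q:\Lambda]=\ell^{r_s}$ and $[\Lambda':\Lambda]=|Z|$, the terms of the complexes give
$$\ell^{N_s}\big/\big(\ell^{r_s}/|Z|\big)^2.$$
Neither complex has $H^0$. The first has torsion free $H^1$, and $H^2$ of order $|Z|$. By duality the second has $H^2=0$, and its $H^1$ is an extension of $H^1(\CK)^*$ by a group of order $|Z|$. So the cohomology gives $\delta\,|Z|^2$. Hence $\delta=\ell^{N_s-2r_s}$, which is $\ell^{2e}$ by Lemma \ref{curve}. \qed

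\section{The Donaldson formula}

\begin{theorem}\label{donaldson}
There is an integer $k_0(G)$ with the following property. For $k\ge k_0(G)$ and every K3 surface $S$ with an ample class $H$, the space $X$ is irreducible and
$$\mu(H)^{2n}=c_{G,k}\,\frac{(2n)!}{n!}\Big(\frac{H^2}2\Big)^n .$$
\end{theorem}

{\sl Proof:} We start with the elliptic surface and the chamber of \S4. Let $X_1,\dots,X_p$ be the components of $X$. The intersection number $D_i(L)=\mu(L)^{2n}\cdot X_i$ is a homogeneous polynomial of degree $2n$ on $\Pic S$. Put $\varphi_i(x)=D_i(\sigma+(x+1)F)$.

Let $L$ be a primitive class in the chamber with $x=L^2/2$ large. Then $\sigma+(x+1)F$ is another such class with the same square. By Proposition \ref{invariance}, $D_i(L)=\varphi_j(L^2/2)$ for some $j$. These classes $L$ are Zariski dense, so for each $i$ the equality holds identically with one $j$. Homogeneity then forces $D_i(L)=c_i(L^2/2)^n$, and $c_i>0$ by ampleness. Comparing the coefficients of $u^nv^n$ for $L=u\sigma+vF$, we get
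$$c_i=\binom{2n}n\,\mu(\sigma)^n\mu(F)^n\cdot X_i.$$
Thus $\mu(F)^n\ne0$ on $X_i$, and every $X_i$ dominates $\BP(A)$. The general fiber of $f$ is irreducible, so $p=1$. By \ref{sections} and Proposition \ref{polarization},
$$\mu(\sigma)^n\mu(F)^n=n!\,\ell^{\,e}\prod m_i^{-\nu_i}=n!\,c_{G,k}.$$
This proves the theorem in our chamber. By Proposition \ref{invariance} it holds for all K3 surfaces and all primitive $H$ of sufficiently large square.

Now fix any positive even value of $H^2$. By the surjectivity of the period map there is a K3 surface with
\begin{equation}\label{ranktwo}
\Pic S=\BZ H\oplus\BZ D,\qquad H\cdot D=0,\qquad D^2<-\max(N_0,2),
\end{equation}
on which $H$ is ample. The class $H$ lies on no wall. Its chamber contains a Zariski dense set of primitive classes of large square. So $X$ is irreducible, and the formula, being a polynomial identity on $\Pic S$, holds for $H$. Proposition \ref{invariance} extends this to all primitive $H$, and homogeneity to all $H$. \qed

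\section{The Verlinde formula}

In this section $G$ is of type $D_r$ with $r\ge4$, or of type $E$. So $\ell=1$, and $\mu(\sigma)$ is a principal polarization on the general fiber of $f$. Until Theorem \ref{verlinde}, $S$ is the elliptic surface of \S3.

\subsection{Change of polarization}

\begin{lemma}\label{change}
For $L\in\Pic S$, the space $H^0(M(S,H),\mu(L))$ does not depend on the ample class $H$. It is zero for $L=\sigma-jF$ with $j>0$.
\end{lemma}

{\sl Proof:} Let $H_0$ lie on a wall, and let $H$ lie in an adjacent chamber. By Theorem \ref{donaldson}, $M(S,H_0)$ is a dense open subset of $M(S,H)$. So $X(S,H_0)$ and $X(S,H)$ are birational terminal varieties with trivial canonical bundle. Such varieties are isomorphic in codimension one. Hence $M(S,H_0)$ has complement of codimension at least $2$ in both, and the first claim follows.

Differentiating the formula of Theorem \ref{donaldson} inside a chamber, we see that $\mu(L)\mu(H)^{2n-1}$ is a positive multiple of $L\cdot H$. So if $\mu(L)$ has a nonzero section, then $L\cdot H\ge0$ for all ample $H$. But $(\sigma-jF)\cdot(\sigma+2F)=-j$, and $\sigma+2F$ is a limit of ample classes. \qed

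\subsection{The theta divisor}
On the stack of $G$-bundles on $\BP^1$, the bundle $\Theta$ has a section that vanishes exactly at the nontrivial bundles. Its divisor corresponds to the Schubert divisor $\Delta_0$ of \cite{fgk}. Restricting bundles to $\sigma$, we get a section $\tau$ of $\mu(\sigma)$.

\begin{lemma}\label{nonzero}
If $k$ exceeds a bound depending only on $G$, then $\tau\ne0$.
\end{lemma}

{\sl Proof:} By the proof of Lemma \ref{change} we may take $H=\sigma+3F$. Let $\Gamma\subset S-\sigma$ consist of $j\ge4$ points on distinct fibers, and consider a general extension
$$0\to\CO(-F)\to V\to I_\Gamma(F)\to0.$$
It is locally free by the Cayley--Bacharach criterion, and $c_2(V)=j$. The map $H^1(S,\CO(-2F))\to H^1(\sigma,\CO(-2))$ is surjective. So $V|_\sigma$ is the nonsplit extension of $\CO(1)$ by $\CO(-1)$, which is trivial. A line subbundle of nonnegative degree would give a curve of degree at most $1$ through $\Gamma$. Such a curve is $\sigma$ or a fiber, so there is none, and $V$ is stable.

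The centralizer of the highest root subgroup $SL_2\subset G$ has semisimple identity component. Together with a principal $SL_2$ of that component, it gives a homomorphism $SL_2\times SL_2\to G$ with no nonzero invariants in $\fg$. Let $\iota$ be the Dynkin index of the second factor; that of the first is $1$. Take bundles $V_1,V_2$ as above with $c_2(V_2)=4$ and $c_2(V_1)=k-4\iota>4$.

Their Chern classes differ, so their joint holonomy is $SL_2\times SL_2$. The induced $G$-bundle $E$ is an instanton with $c_2=k$, it is trivial on $\sigma$, and $H^0(\ad E)=H^2(\ad E)=0$. Its deformations form a smooth family of dimension $2n$. By the implicit function theorem the small deformations are again instantons, and they remain trivial on $\sigma$. By Lemma \ref{small} a very general one has holonomy $G$. This is a point of $M$ where $\tau\ne0$. \qed

\subsection{Sections of the determinant bundle}
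We return to the chamber of \S4.

\begin{lemma}\label{equidim}
All fibers of $f:M\to\BP(A)$ have dimension at most $n$.
\end{lemma}

{\sl Proof:} The tangent space to a general fiber is $H^1(\BP^1,\pi_*\ad E)\subset H^1(S,\ad E)$. It is isotropic for $\omega$, because the cup product on it factors through $H^2(\BP^1,\CO)=0$.

Let $\widetilde X\to X$ be a resolution. As $X$ has rational singularities, the conjugate form $\bar\omega$ defines a class in $H^2(\widetilde X,\CO)=H^2(X,\CO)$, and hence a section of $R^2f_*\CO_X$. This section vanishes generically. Since $K_X$ is trivial, $R^2f_*\CO_X$ is the second direct image of the dualizing sheaf of $\widetilde X$. It is therefore torsion free by Koll\'ar's theorem \cite{ko1}, and our section is zero.

So $\bar\omega$, and with it $\omega$, pulls back to zero on every smooth projective variety that maps into a fiber of $\widetilde X\to\BP(A)$. Thus all fibers of $f$ in $M$ are isotropic. \qed

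\begin{proposition}\label{free}
For every $j$ we have $H^0(M,\mu(\sigma+jF))=\tau\cdot\BC[A]_j$.
\end{proposition}

{\sl Proof:} Let $s$ be a nonzero section. By Proposition \ref{polarization}, $\mu(\sigma)$ has exactly one section on a general fiber, up to a scalar. By Lemma \ref{nonzero} this section is $\tau$. So $s=\tau\,\phi_1/\phi_2$, where $\phi_1,\phi_2\in\BC[A]$ are coprime homogeneous polynomials whose degrees differ by $j$.

By Lemma \ref{equidim}, no divisor of $M$ maps into $\{\phi_1=\phi_2=0\}$. Therefore $\tau/\phi_2$ has no poles, and it is a nonzero section of $\mu(\sigma-(\deg\phi_2)F)$. By Lemma \ref{change}, $\phi_2$ is constant. \qed

\begin{theorem}\label{verlinde}
Let $G$ be of type $D_r$ with $r\ge4$, or of type $E$. There is an integer $k_0(G)$ with the following property. For $k\ge k_0(G)$ and every K3 surface $S$ with a primitive ample class $H$ of square $2g-2$, the higher cohomology of $\mu(H)$ on $X$ vanishes, and $\dim H^0(X,\mu(H))$ is the coefficient of $t^g$ in
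$$\prod_{i=0}^r(1-t^{m_i})^{-(m_ik-2d_i+1)}.$$
\end{theorem}

{\sl Proof:} The vanishing is Proposition \ref{invariance}(a). Write $\psi(g)$ for the coefficient in question. For large $g$ the class $\sigma+gF$ lies in the chamber of \S4. So Proposition \ref{free}, formula \eqref{hilbert} and Proposition \ref{invariance}(b) prove the theorem for large $g$.

For arbitrary $g\ge2$ take the surface \eqref{ranktwo}, and let $X$ correspond to the chamber of $H$. Choose a multiple $\rho$ of all the $m_i$ such that $\mu(L)$ is Cartier on $X$ for every $L\in\rho\Pic S$. Then $L\mapsto\chi(X,\mu(L))$ is a polynomial function on the coset $H+\rho\Pic S$.

The function $\psi$ is polynomial on the nonnegative integers of each residue class modulo $\rho$. So $L\mapsto\psi(L^2/2+1)$ is also polynomial on the part of the coset where $L^2>0$. The two polynomials agree on the primitive classes of large square in the chamber, and these are Zariski dense in the coset. Hence they agree at $H$. Proposition \ref{invariance}(b) completes the proof. \qed

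\begin{remark}
For fixed $g$ and $k\to\infty$, the dimension in Theorem \ref{verlinde} is asymptotic to $|Z|^gk^g/g!$. The factor $|Z|^g$ is the level one Verlinde number of a curve of genus $g$.

For $E_8$ and $g=2$ the dimension is $\binom{k+14}2-72$. Restricting a bundle to the curves of the net $|H|$ and evaluating the unique theta function of level one gives a ternary form of degree $k+12$. Such forms make up a space of dimension $\binom{k+14}2$, and $72$ is the number of cuspidal curves in the net. This suggests a duality between $H^0(X,\mu(H))$ and sections of the sheaf of conformal blocks on $|H|$, which we have not proved.
\end{remark}

\end{document}
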